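\documentclass[journal,a4paper]{IEEEtran}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Wm}{\mathbf{W}}
\newcommand{\Xm}{\mathbf{X}}
\newcommand{\Zm}{\mathbf{Z}}
\newcommand{\Om}{\mathbf{O}}
\newcommand{\Um}{\mathbf{U}}
\newcommand{\Cm}{\mathbf{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Quasi-Polynomial Non-Local Quantum Computation from Private Information Retrieval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In non-local quantum computation (NLQC), two parties apply a joint unitary to their qubits using shared entanglement and one simultaneous exchange of messages. The cost of this task limits the security of quantum position verification. Efficient protocols are known when a small quantum operation is controlled by classical inputs. For an arbitrary diagonal unitary on $n$ qubits, however, the best known cost has been exponential, and those with entries $\pm1$ have been studied as candidates for an exponential lower bound. In this paper, it is shown that no such bound holds. Every diagonal $\pm1$ unitary can be implemented exactly with quasi-polynomially many EPR pairs and classical bits, and with error $\varepsilon$ at cost $2^{O(\log^4 n)}\log(1/\varepsilon)$. The protocol evaluates a private information retrieval scheme in the phases of entangled states, in such a way that only the sum of the answers has a non-local effect. Further, the quasi-polynomial bound is extended to every product of a constant number of Clifford, diagonal and permutation unitaries, and hence to every classical reversible computation on quantum inputs.
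\end{abstract}

\section{Introduction}

Non-local quantum computation (NLQC) replaces an interaction between two quantum systems by entanglement and a single simultaneous exchange of messages. Its main application is quantum position verification \cite{KMS,BCF}, where a prover certifies a location by processing the qubits of distant verifiers within a time limit. An NLQC protocol for the prover's operation is an attack by two parties who stand elsewhere. Every unitary on $n$ qubits can be implemented in this way \cite{Vaidman,BCF}, and $2^{O(n)}$ EPR pairs suffice for constant error \cite{BK}. The known lower bounds for unrestricted protocols are linear in $n$. For a survey of this gap, see \cite{MayNotes}.

Better protocols are known for special tasks. Speelman \cite{Speelman} treated circuits of low $T$-depth. In $f$-routing, one qubit has to reach the party selected by a function $f$ of two \emph{classical} inputs. Allerstorfer \emph{et al.} \cite{ABMSV} solved this task at cost $2^{O(\sqrt{n\log n})}$, and Bogner \cite{Bogner} with linear entanglement but exponentially long messages. Very recently, a protocol of polynomial cost was presented by May \cite{MayCDS}. Such bounds carry over to other classically controlled tasks \cite{Bluhm}. The protocols for general $f$ reveal the inputs of $f$ to both parties, so they do not apply when the inputs are in superposition.

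The basic task with inputs in superposition is the \emph{sign unitary} $\ket{x}\ket{y}\mapsto(-1)^{f(x,y)}\ket{x}\ket{y}$. Junge \emph{et al.} \cite{JKPP} based a position verification protocol on these unitaries. They proved exponential lower bounds for attacks that depend regularly on the signs, and showed that a conjecture on type constants of Banach spaces would remove the restriction. Moreno-Cuadrado \emph{et al.} \cite{MPP} recently proved exponential lower bounds for sign unitaries against strategies of low degree. To our knowledge, no subexponential upper bound was known. The closest result is a conversion of private simultaneous message protocols into coherent evaluations of $f$, which reaches only constant fidelity \cite{ABMSV}. Table~\ref{tab:costs} compares the known costs with the new ones.

\begin{table*}[t]
\centering
\caption{Upper bounds on the cost of NLQC for inputs of size $n$. The cost counts both entanglement and communication. The error is an arbitrarily small constant unless stated otherwise.}
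\label{tab:costs}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|cc|cc|}
\hline
\textsc{Task} & Previous & ref. & This paper & ref.\\
\hline
$f$-routing (classical control) & $n^{O(1)}$ & \cite{MayCDS} & -- & \\
\hline
Sign unitary, coherent function evaluation & $2^{O(n)}$ & \cite{BK} & $2^{O(\log^{4}n)}$ & Theorem~\ref{thm:approx}\\
 & & & $2^{O(\log^{16}n)}$, no error & Theorem~\ref{thm:exact}\\
\hline
Product of $O(1)$ Clifford, diagonal and permutation unitaries & $2^{O(n)}$ & \cite{BK} & $2^{(\log n)^{O(1)}}$ & Corollary~\ref{cor:monomial}\\
\hline
Arbitrary unitary & $2^{O(n)}$ & \cite{BK} & -- & \\
\hline
\end{tabular}
\end{table*}

Our protocol resembles an idea from quantum private information retrieval (PIR). Allaix \emph{et al.} \cite{AHPH}, building on Song and Hayashi \cite{SH}, take a classical PIR scheme in which the file is the sum of the answers. The answers are not transmitted. They are applied as operators to maximally entangled pairs, only their sum survives, and the random outcomes of the intermediate measurements are removed by one final correction. In \cite{AHPH} this is used to raise the retrieval rate.

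\subsection{Contributions}

We use PIR to apply a gate instead of downloading a file. One party writes all possible answers of a PIR server into the signs of shared EPR pairs, and the other selects queries in superposition. Privacy of the queries guarantees that the measurements do not collapse the input. We then arrange four answers so that their sum is the only part of the resulting gate that acts across the two output registers. The individual answers become local errors, which can be corrected after the exchange.

This gives protocols of quasi-polynomial cost for all sign unitaries (Theorems~\ref{thm:exact} and~\ref{thm:approx}), and so rules out exponential lower bounds for this family. In particular, the protocol of \cite{JKPP} has a perfect attack with quasi-polynomially many qubits (Corollary~\ref{cor:game}).

Further, we reduce the errors to Weyl operators, which makes the scheme composable. The bound then extends to all circuits with a constant number of sign layers separated by arbitrary Clifford unitaries (Theorem~\ref{thm:layers}). The case of an arbitrary unitary is not settled here.

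The classical ingredient is the recent two-server PIR scheme of Ball, Podolskii and Prior \cite{BPP}. The Appendix contains a complete proof of the variant that we need. Apart from textbook facts, the only result used without proof is the routing protocol of \cite{MayCDS}, and it enters only Theorem~\ref{thm:approx}.

\section{Basics on NLQC and PIR}

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$, and logarithms are to base two. The inner product of two vectors over $\F_2$ is $\ip{a}{b}$. For $S\subseteq[n]$, let $x^S=\prod_{i\in S}x_i$, and let $x_S$ be the restriction of $x$ to $S$.

A function from $\F_2^n$ to a field of characteristic two has a unique expansion $\sum_S c_Sx^S$. Its \emph{degree} is the largest $|S|$ with $c_S\neq0$. The coefficient of $x^{[n]}$ equals the sum of all values of the function.

A quantity is \emph{quasi-polynomial} in $N$ if it is at most $2^{(\log N)^{\kappa}}$ for some constant $\kappa$ and all $N\geq4$. Such bounds are closed under sums, products and composition.

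\subsection{Quantum Computation}\label{sec:QC}

We use the standard formalism of \cite{NC}. An EPR pair is the state $\ket{\Phi}=(\ket{00}+\ket{11})/\sqrt2$, and $\ket{+}=(\ket0+\ket1)/\sqrt2$. The \emph{Weyl operators} on $n$ qubits are $\Wm(a,b)=\Zm^a\Xm^b$ with $a,b\in\F_2^n$, where $\Zm^a\ket{z}=(-1)^{\ip{a}{z}}\ket{z}$ and $\Xm^b\ket{z}=\ket{z+b}$. Conjugation by a \emph{Clifford unitary} maps Weyl operators to Weyl operators, up to a phase. To \emph{teleport} a register will mean to perform the Bell measurements only. The receiver then holds the state up to a Weyl operator known to the sender.

For $f\colon\F_2^n\to\F_2$, the \emph{sign unitary} is $\Om_f\ket{z}=(-1)^{f(z)}\ket{z}$. It satisfies
\begin{equation}\label{eq:shift}
\Om_F\Wm(a,b)=\Wm(a,b)\Om_f \quad\text{for } F(z)=f(z+b).
\end{equation}

\subsubsection*{Phase query protocol}
Alice knows a \emph{table} $A\colon\F_2^L\to\F_2$. Bob holds a data register with basis states $\ket z$, and for each $z$ he knows a bijection $q_z$ of $\F_2^L$. They share $L$ EPR pairs, that is, the state $2^{-L/2}\sum_\tau\ket\tau\ket\tau$.
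\begin{enumerate}
\item Alice applies $\Om_A$ to her halves and measures them in the Hadamard basis, with outcome $k\in\F_2^L$.
\item Bob applies $\ket z\ket\tau\mapsto\ket z\ket{q_z^{-1}(\tau)}$ and measures his halves in the computational basis, with outcome $\rho\in\F_2^L$.
\end{enumerate}
The first step leaves Bob's halves in the unnormalized state $2^{-L}\sum_\tau(-1)^{A(\tau)+\ip k\tau}\ket\tau$, and the second selects the term $\tau=q_z(\rho)$. Hence the data undergo the map
\begin{equation}\label{eq:query}
\ket z\mapsto 2^{-L}(-1)^{A(q_z(\rho))+\ip{k}{q_z(\rho)}}\ket z .
\end{equation}

For translations $q_z$ this is gate teleportation \cite{GC} of a diagonal gate. Storing the answers of a PIR server in the signs of a state goes back to Kerenidis and de Wolf \cite{KdW}.

\subsection{Non-Local Quantum Computation}

\begin{definition}[NLQC protocol]
Let $\Um$ be a unitary on $n$ qubits, and let each input qubit and each output qubit be assigned to Alice or to Bob. In an \emph{NLQC protocol}, the parties share a state that is independent of the input, act locally, exchange one message each simultaneously, and act locally again. The \emph{error} is the diamond-norm distance between the resulting channel and that of $\Um$. The protocol is \emph{exact} if the error is zero. The \emph{cost} is the number of qubits in the shared state plus the number of bits and qubits exchanged.
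\end{definition}

All our bounds hold for every assignment of the inputs and outputs. As is standard, local computation is not charged.

Most of the work is done before the exchange, while Bob holds all the data. The \emph{record} of a party is the classical information that it holds at a given moment. Both records are sent in the exchange.

\begin{definition}[Determined quantity]
A quantity is \emph{determined} if it is a publicly known function of the two records. It is \emph{$\ell$-determined} if it depends only on Alice's record and on $\ell$ bits of Bob's record, in fixed positions.
\end{definition}

Before the exchange, neither party need know the value of an $\ell$-determined quantity. Alice can, however, list its values for all $2^\ell$ choices of Bob's bits. This list will serve as a database.

\begin{definition}[Silent procedure]
A \emph{silent procedure} consists of local operations on the data, on auxiliary qubits and on shared EPR pairs. Its \emph{size} is the number of pairs plus the number of bits added to the records. It \emph{applies} a determined unitary $\mathbf G$ if, for every list of outcomes, it acts on the data as a scalar multiple of $\mathbf G$ and leaves the auxiliary qubits in a state independent of the data.
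\end{definition}

The outcomes of such a procedure are independent of the data, and its action is the same when the data are entangled with a reference system. Alice's operations commute with Bob's, so we may describe them in an interleaved order although neither party waits for the other. When a procedure below starts from an $\ell$-determined quantity, the determined quantities that it produces depend on Bob's record only through these $\ell$ bits and the outcomes of that procedure.

\subsection{Private Information Retrieval}

In two-server PIR \cite{CGKS}, a user retrieves the entry $f(x)$ of a database $f\colon\F_2^N\to\F_2$ while hiding $x$ from each server. We need a scheme in which one answer is a single bit that is simply added to the result.

\begin{lemma}[cf.\ \cite{BPP}]\label{lem:pir}
For every $N\geq2$ there are integers $t=t(N)=O(\log^2N)$ and $L=L(N)=2^{O(\log^4N)}$, and bijections $Q_x$ of $\F_2^L$ for $x\in\F_2^N$, with the following properties. Let $m(x)$ be the vector of all monomials $x^S$ with $|S|\leq t$, and let $V=V(N)\leq(N+1)^t$ be its length.
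\begin{enumerate}
\item[(a)] For fixed $\rho$, every bit of $Q_x(\rho)$ has degree at most $t$ as a function of $x$.
\item[(b)] For every $f\colon\F_2^N\to\F_2$ there are maps $A_f\colon\F_2^L\to\F_2$ and $B_f\colon\F_2^L\to\F_2^V$ such that, for all $x$ and $\rho$,
\begin{equation}\label{eq:pir}
f(x)=A_f(Q_x(\rho))+\ip{B_f(\rho)}{m(x)} .
\end{equation}
\end{enumerate}
\end{lemma}

The two queries are $Q_x(\rho)$ and $\rho$, for a uniformly random $\rho$. An identity of this form is the central result of \cite{BPP}, where smaller exponents are obtained, and we claim no novelty for Lemma~\ref{lem:pir}. The proof in the Appendix gives up some efficiency in order to be short.

\section{Two-qubit example with a shared control bit}\label{sec:example}

We first treat the smallest case, which is also a subroutine of the general scheme. Alice knows a bit $d$. Bob knows a bit $\delta$ and holds two qubits with basis states $\ket u\ket v$. They want to apply the sign $(-1)^{d\delta uv}$, and in the end Alice should hold the first qubit.

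\textbf{Preparation Step}. The parties share two EPR pairs.

They run one phase query with
\[
A(i,j)=d\,ij,\qquad q_{uv}(i,j)=(i+\delta u,\;j+\delta v).
\]
Let $(k_1,k_2)$ be Alice's outcome and $(i,j)$ be Bob's. Up to a term independent of $u$ and $v$, the exponent in \eqref{eq:query} is
\begin{equation}\label{eq:example}
d\delta\,uv+\delta(dj+k_1)\,u+\delta(di+k_2)\,v .
\end{equation}
The first term is the desired gate, and the others act on one qubit each. If Bob now sends the first qubit and the records are exchanged, each party can remove its own term.

The coefficient of $uv$ is the sum of the four answers $A(q_{uv}(i,j))$, and it is the only quantity that has to be right before the exchange.

For vectors $d,\delta\in\F_2^r$, the parties repeat the query for each coordinate. This silent procedure uses $2r$ pairs and applies
\begin{equation}\label{eq:ip}
\ket u\ket v\mapsto(-1)^{\ip d\delta uv+eu+e'v}\ket u\ket v
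\end{equation}
with determined bits $e$ and $e'$.

\section{NLQC for sign unitaries}\label{sec:sign}

Let Bob hold $n$ qubits, divided into registers $\cX$ and $\cY$, with basis states $\ket z=\ket x\ket y$. Let $F\colon\F_2^n\to\F_2$ be an $\ell$-determined function, and let $\beta\in\F_2^\ell$ be the relevant bits of Bob's record. We present a silent procedure that applies $\Om_F$ up to separate errors on $\cX$ and on $\cY$.

Put $N=n+\ell\geq2$, and let $t$, $L$ and $V$ be as in Lemma~\ref{lem:pir}. The lemma is used a second time with $N'=\ell+L$ in place of $N$, and we mark the resulting objects by a prime. Let
\[
\Omega=\F_2\times\F_2\times\F_2^{L'}\times\F_2^{V'},\qquad L''=2+L'+V' .
\]

\subsection{A scheme with local errors}\label{sec:scheme}

\textbf{Preparation Step}. The parties share $L+3L''V$ EPR pairs.

\begin{enumerate}
\item Alice forms the database $f\colon\F_2^N\to\F_2$ whose entry at $(z,\tilde\beta)$ is the value that $F(z)$ would have if Bob's bits were $\tilde\beta$. The parties run a phase query with the table $A_f$ and the bijections $q_z=Q_{(z,\beta)}$. Call the outcomes $k$ and $\rho$, and define the \emph{remainder} $R$ and its coefficients by
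\begin{equation}\label{eq:remainder}
\begin{split}
R(z)&=\ip{B_f(\rho)}{m(z,\beta)}+\ip{k}{Q_{(z,\beta)}(\rho)}\\
&=\sum_{S,T}c_{S,T}\,x^Sy^T .
\end{split}
\end{equation}
Each $c_{S,T}$ is a function of Alice's record and of $\eta=(\beta,\rho)\in\F_2^{N'}$.

\item For each pair of nonempty sets $S,T$ with $|S|+|T|\leq t$, the parties perform the following steps.
\begin{enumerate}
\item Bob computes $u=x^S$ and $v=y^T$ coherently into two auxiliary qubits.

\item Alice forms the database $c\colon\F_2^{N'}\to\F_2$ that lists $c_{S,T}$ for all values of $\eta$. She defines a table on $\Omega$ by
\begin{align*}
A(0,j,\sigma,s)&=\ip{B'_c(\sigma)}{s},\\
A(1,0,\sigma,s)&=A'_c(\sigma),\\
A(1,1,\sigma,s)&=0 .
\end{align*}
Bob defines a bijection $P$ of $\Omega$ by
\begin{align*}
P(0,j,\sigma,s)&=(0,j,\sigma,s+j\,m'(\eta)),\\
P(1,j,\sigma,s)&=(1,j,Q'_\eta(\sigma),s),
\end{align*}
and sets $q_{uv}(i,j,\sigma,s)=P(i+u,j+v,\sigma,s)$. They run a phase query on the two auxiliary qubits. Call Alice's outcome $d$ and Bob's outcome $\omega$.

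\item Bob computes the classical vector $\delta=\sum_{u,v\in\F_2}q_{uv}(\omega)$. The parties run procedure \eqref{eq:ip} on the two auxiliary qubits, with the vectors $d,\delta\in\F_2^{L''}$.

\item Bob uncomputes $u$ and $v$.
\end{enumerate}
\end{enumerate}

\begin{remark}\label{rem:privacy}
Since $Q_x$ is a bijection, the query $Q_x(\rho)$ is uniform for every index. In PIR this is the privacy of the user. Here it makes Bob's outcome independent of the data, so that superpositions survive. It also lets Alice act as a server without receiving any query.
\end{remark}

\begin{remark}\label{rem:oblivious}
None of Bob's operations depends on $F$. The table in Step~2b replaces the long answer $B'_c$ by two one-bit answers, a standard device \cite{CGKS} that is also used in \cite{BPP}.
\end{remark}

\subsection{Properties of the scheme}

\begin{lemma}\label{lem:correct}
The scheme of Section~\ref{sec:scheme} is a silent procedure that applies $(\Om_g\otimes\Om_h)\Om_F$, where $g(x)$ and $h(y)$ are determined functions.
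\end{lemma}
\begin{proof}
Alice's tables depend only on her record and Bob's bijections only on his, so no communication is needed. By \eqref{eq:query} and \eqref{eq:pir}, Step~1 multiplies $\ket z$ by $(-1)^{F(z)+R(z)}$. The first summand of $R$ in \eqref{eq:remainder} has degree at most $t$ in $z$ by the definition of $m$, and so does the second by Lemma~\ref{lem:pir}(a). Thus $c_{S,T}=0$ whenever $|S|+|T|>t$.

Fix $S$ and $T$, and write $\omega=(i,j,\sigma,s)$. Step~2b applies the sign with exponent
\[
E(u,v)=A(q_{uv}(\omega))+\ip{d}{q_{uv}(\omega)} .
\]
The coefficient of $uv$ in $E$ is the sum of its four values. As $(u,v)$ runs over $\F_2^2$, so does $(i+u,j+v)$. Therefore
\begin{align*}
\sum_{u,v}A(q_{uv}(\omega))
&=\ip{B'_c(\sigma)}{s}+\ip{B'_c(\sigma)}{s+m'(\eta)}\\
&\quad+A'_c(Q'_\eta(\sigma))\\
&=\ip{B'_c(\sigma)}{m'(\eta)}+A'_c(Q'_\eta(\sigma))\\
&=c(\eta)=c_{S,T},
\end{align*}
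where the third equality is \eqref{eq:pir}. The coefficient of $uv$ in $E$ is hence $c_{S,T}+\ip d\delta$. Step~2c adds $\ip d\delta$ to it and otherwise changes only the affine terms. All these operators are diagonal, so Step~2d returns the auxiliary qubits to $\ket0\ket0$. Up to a constant, the pair $(S,T)$ thus contributes the exponent
\[
c_{S,T}\,x^Sy^T+e_{S,T}\,x^S+e'_{S,T}\,y^T
\]
with determined bits $e_{S,T}$ and $e'_{S,T}$. Summing over all pairs cancels every monomial of $R$ that involves both registers. What is left has the form $F(x,y)+g(x)+h(y)$.
\end{proof}

\begin{lemma}\label{lem:size}
The scheme of Section~\ref{sec:scheme} has size $2^{O(\log^{16}N)}$.
\end{lemma}
\begin{proof}
We have $\log N'=O(\log^4N)$, and so $\log L''=O(\log^4N')=O(\log^{16}N)$. Step~2 is run at most $V$ times, always with the same index $\eta$, and each run uses $L''+2L''$ pairs. Each pair adds one bit to each record.
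\end{proof}

\begin{theorem}\label{thm:exact}
Every sign unitary on $n\geq2$ qubits has an exact NLQC protocol of cost $2^{O(\log^{16}n)}$. The protocol uses only EPR pairs and classical messages.
\end{theorem}
\begin{proof}
Let the unitary be $\Om_f$ and the input be $\ket\psi$. Alice teleports her qubits to Bob, who then holds $\Wm(a,b)\ket\psi$ with $(a,b)$ in Alice's record. The function $F(z)=f(z+b)$ is $0$-determined. Let $\cX$ consist of the qubits that Alice has to output, and $\cY$ of the others. The parties run the scheme of Section~\ref{sec:scheme}. By Lemma~\ref{lem:correct} and \eqref{eq:shift}, the state becomes
\[
(\Om_g\otimes\Om_h)\,\Wm(a,b)\,\Om_f\ket\psi .
\]
Bob teleports $\cX$ to Alice, and the records are exchanged. Both parties now know $g$, $h$, $a$, $b$ and the Weyl operator of the last teleportation. All the corresponding errors are tensor products across $\cX$ and $\cY$, so they can be inverted locally. The cost follows from Lemma~\ref{lem:size}.
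\end{proof}

In the protocol of \cite{JKPP}, one party receives two registers of dimension $d_0$ that are maximally entangled with the verifier. The other receives a classical list of $d_0^2$ signs. The parties have to apply these signs and return one register from each side. Classical communication is free.

\begin{corollary}\label{cor:game}
This task can be performed with success probability one using $2^{O((\log\log d_0)^{16})}$ qubits in total.
\end{corollary}
\begin{proof}
Embed the registers into $n=2\lceil\log d_0\rceil$ qubits. Their holder plays Bob. The other party plays Alice and includes the signs in her record. By Remark~\ref{rem:oblivious}, Bob does not need the signs before the exchange, so the proof of Theorem~\ref{thm:exact} applies. The only quantum registers are the data, the EPR pairs and two auxiliary qubits.
\end{proof}

Consequently, the restrictions on the strategies in the exponential bounds of \cite{JKPP,MPP} cannot be removed. Any conjecture that implies a lower bound of $d_0^{\Omega(1)}$ qubits for this task is false.

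The exponent improves if we allow a small error and quantum messages. We use the following result, which combines the protocol of \cite[Sec.~1]{MayCDS} with the conversion of \cite{ABMSV} (see \cite[Thm.~6]{MayCDS}). Suppose that each party has $M$ classical bits, one party has a qubit, and $c$ is any Boolean function of the $2M$ bits. Then, for $0<\varepsilon\leq1/2$, there is an NLQC protocol of cost $M^{O(1)}\log(1/\varepsilon)$ that delivers the qubit to the party selected by $c$, with error at most $\varepsilon$ on every pair of classical inputs.

\begin{theorem}\label{thm:approx}
For $0<\varepsilon\leq1/2$, every sign unitary on $n\geq2$ qubits has an NLQC protocol with error at most $\varepsilon$ and cost $2^{O(\log^4n)}\log(1/\varepsilon)$.
\end{theorem}
\begin{proof}
Proceed as in Theorem~\ref{thm:exact} until the end of Step~1. Each record then has at most $M=L+2n$ bits, and each $c_{S,T}$ is a function of the records. We replace Step~2 by a reduction to routing, in the spirit of \cite{Bluhm}.

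For each pair $(S,T)$ of Step~2, write $u=x^S$ and $v=y^T$. Controlled on the data, Bob prepares two new qubits in the state $(\Xm^u\Zm^v\otimes\mathbf I)\ket\Phi$. If $c_{S,T}=0$, the first qubit is routed to Alice and the second to Bob. If $c_{S,T}=1$, the destinations are swapped. Bob also sends $\cX$ to Alice, and the records are exchanged. Afterwards, Alice applies $\Xm^u$ to the qubit she has received, controlled on $\cX$. Bob applies $\Zm^v$ to his, controlled on $\cY$. With ideal routing, the two qubits end in the state
\begin{align*}
(\Zm^v\otimes\Zm^v)\ket\Phi&=\ket\Phi &&\text{if }c_{S,T}=0,\\
(\Zm^v\Xm^u\Zm^v\otimes\Xm^u)\ket\Phi&=(-1)^{uv}\ket\Phi &&\text{if }c_{S,T}=1 .
\end{align*}
This cancels the term $c_{S,T}x^Sy^T$ of $R$, and the two qubits can be discarded. The other terms of $R$ and the operator $\Wm(a,b)$ are removed locally.

There are at most $2V$ routings, all run in parallel. If each has error $\varepsilon/(2V)$, the total error is at most $\varepsilon$. The cost is $VM^{O(1)}\log(2V/\varepsilon)$, which gives the claim.
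\end{proof}

\begin{remark}
Both theorems cover coherent function evaluation \cite{ABMSV}, the map $\ket z\mapsto\ket z\ket{f(z)}$ with the last qubit delivered apart from the others. It suffices to append a qubit in the state $\ket+$, with basis states $\ket s$, to apply the sign $(-1)^{sf(z)}$, and to finish with a local Hadamard gate.
\end{remark}

\section{NLQC for circuits with Clifford and sign layers}\label{sec:layers}

In this section we compose several sign unitaries. The errors in Lemma~\ref{lem:correct} are arbitrary signs on each register, and a subsequent Clifford unitary would turn them into operators that we cannot handle. We therefore reduce them to Weyl operators. When $\cX$ is a single qubit, its error is already a Weyl operator. The next lemma combines this observation with phase kickback \cite{CEMM} to perform a fine rotation whose only error is a sign.

\begin{lemma}\label{lem:rotation}
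Let $\zeta=\exp(2\pi\mathrm i/2^r)$, and let $\theta$ be an $\ell$-determined integer modulo $2^r$. There is a silent procedure, of size quasi-polynomial in $\ell+r$, that applies
\[
\ket u\mapsto\zeta^{\theta u}(-1)^{eu}\ket u
\]
to one qubit of Bob, where $e$ is a determined bit.
\end{lemma}
\begin{proof}
Identify integers modulo $2^r$ with strings of $r$ bits, and write $\oplus$ for bitwise addition. Bob prepares a register in the state $2^{-r/2}\sum_a\zeta^{-a}\ket a$, and $r$ further qubits in the state $\ket+$.

For each $i\in[r]$, the parties run the scheme of Section~\ref{sec:scheme}. Here $\cX$ is the $i$-th further qubit, with basis states $\ket s$, and $\cY$ carries $(u,a)$. The function $F$ is $s$ times the $i$-th bit of $a+\theta u$, which is $\ell$-determined. By Lemma~\ref{lem:correct}, the error has exponent $b_is+h_i(u,a)$, with $b_i$ and $h_i$ determined. Bob applies a Hadamard gate to each of the $r$ qubits, which puts them in the basis state $\ket{(a+\theta u)\oplus b}$. He then measures the register $a$ in the Hadamard basis, with outcome $d$. Up to a scalar, the map performed so far is
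\[
\ket u\mapsto\ket u\sum_a\zeta^{-a}(-1)^{G(u,a)}\ket{(a+\theta u)\oplus b},
\]
where $G(u,a)=\ip da+\sum_ih_i(u,a)$. Substituting $a=(w\oplus b)-\theta u$ turns the right-hand side into
\[
\zeta^{\theta u}\ket u\sum_w\zeta^{-(w\oplus b)}(-1)^{\tilde F(u,w)}\ket w,
\]
where $\tilde F(u,w)=G(u,(w\oplus b)-\theta u)$.

By Lemma~\ref{lem:size}, the function $\tilde F$ is $\tilde\ell$-determined for some $\tilde\ell$ that is quasi-polynomial in $\ell+r$. The parties run the scheme once more, for $\tilde F$, with $\cX$ carrying $u$ and $\cY$ carrying $w$. This replaces the exponent $\tilde F(u,w)$ by $g(u)+h(w)$, and the state becomes
\[
\zeta^{\theta u}(-1)^{g(u)}\ket u\otimes\sum_w\zeta^{-(w\oplus b)}(-1)^{h(w)}\ket w .
\]
The second factor does not depend on $u$, so the claim holds with $e=g(0)+g(1)$. The size is bounded by a second application of Lemma~\ref{lem:size}.
\end{proof}

\begin{lemma}\label{lem:weyl}
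Let $F\colon\F_2^n\to\F_2$ be $\ell$-determined. There is a silent procedure, of size quasi-polynomial in $n+\ell$, that applies $\Zm^e\Om_F$ with a determined vector $e\in\F_2^n$.
\end{lemma}
\begin{proof}
The parties run Step~1 of Section~\ref{sec:scheme}. As in the proof of Lemma~\ref{lem:correct}, it applies $\Om_R\Om_F$, where $R$ is $(\ell+L)$-determined and has degree at most $t$.

Let $p_S(z)\in\{0,1\}$ be the parity of $z_S$. For nonempty $T$, expanding $\prod_{i\in T}(1-(-1)^{z_i})/2$ gives the identity of real numbers
\[
z^T=2^{1-|T|}\sum_{\emptyset\neq S\subseteq T}(-1)^{|S|+1}p_S(z).
\]
Insert this into $(-1)^{z^T}=\exp(\pi\mathrm i\,z^T)$ for every nonconstant monomial of $R$. With $\zeta=\exp(2\pi\mathrm i/2^t)$ we obtain
\[
(-1)^{R(z)}=(-1)^{R(0)}\prod_{1\leq|S|\leq t}\zeta^{\theta_Sp_S(z)}
\]
for integers $\theta_S$ that are $(\ell+L)$-determined.

For each such $S$, Bob computes $p_S(z)$ into an auxiliary qubit, the parties apply Lemma~\ref{lem:rotation} to it with $\theta=\theta_S$, and Bob uncomputes it. Together these steps cancel $\Om_R$. The error of each is a determined power of $(-1)^{p_S(z)}$, that is, of $\prod_{i\in S}\Zm_i$. There are at most $V$ steps, and each has size quasi-polynomial in $\ell+L+t$.
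\end{proof}

\begin{theorem}\label{thm:layers}
There is an absolute constant $\kappa$ with the following property. Let $n\geq4$, $D\geq1$ and
\[
\Um=\Cm_D\Om_{f_D}\Cm_{D-1}\cdots\Cm_1\Om_{f_1}\Cm_0,
\]
where the $\Cm_j$ are Clifford unitaries on $n$ qubits and the $f_j$ are arbitrary Boolean functions. Then $\Um$ has an exact NLQC protocol, with EPR pairs and classical messages only, of cost at most $2^{(\log n)^{\kappa^D}}$.
\end{theorem}
\begin{proof}
As in \cite{Speelman}, we carry a Weyl error through the circuit. Alice first teleports her qubits to Bob. We maintain that Bob holds the correct intermediate state up to a determined operator $\Wm(a,b)$. He applies each Clifford layer himself, which preserves this property. For a layer $\Om_{f_j}$, the parties use Lemma~\ref{lem:weyl} with the determined function $F(z)=f_j(z+b)$, taking $\ell$ to be the length of Bob's entire record. By \eqref{eq:shift}, the property is preserved again. At the end, Bob teleports Alice's output qubits to her, the records are exchanged, and the Weyl error is removed locally.

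Let $N_j$ be $n$ plus the total size of the procedures for the first $j$ sign layers. By Lemma~\ref{lem:weyl}, there is a constant $\kappa_0\geq2$ with $\log N_{j+1}\leq(\log N_j)^{\kappa_0}$. Hence $\log N_D\leq(\log n)^{\kappa_0^D}$. Including the teleportations, the cost is at most $8N_D$, so $\kappa=2\kappa_0$ suffices.
\end{proof}

The cost is quasi-polynomial for constant $D$, and it is still $2^{n^{o(1)}}$ for $D\leq(\log\log n)/(2\log\kappa)$.

Call a unitary \emph{monomial} if it has the form $\ket z\mapsto\exp(2\pi\mathrm i\,\varphi(z))\ket{\sigma(z)}$, with a real function $\varphi$ and a permutation $\sigma$ of $\F_2^n$.

\begin{corollary}\label{cor:monomial}
Every product of a constant number of Clifford and monomial unitaries on $n$ qubits has an NLQC protocol with error at most $\varepsilon$ and cost quasi-polynomial in $n+\log(1/\varepsilon)$. If all phases of the monomial factors are $2^r$-th roots of unity, there is an exact protocol of cost quasi-polynomial in $n+r$.
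\end{corollary}
\begin{proof}
Consider a monomial factor for which $2^r\varphi$ takes integer values. Bob appends $r$ qubits in the state $2^{-r/2}\sum_a\zeta^{-a}\ket a$, where $\zeta=\exp(2\pi\mathrm i/2^r)$. The permutation
\[
\tilde\sigma(z,a)=(\sigma(z),\;a+2^r\varphi(z)\bmod 2^r)
\]
then applies the factor and leaves the appended state unchanged. With $n+r$ more auxiliary qubits, $\tilde\sigma$ is realized by
\[
\ket w\ket0\mapsto\ket w\ket{\tilde\sigma(w)}\mapsto\ket0\ket{\tilde\sigma(w)}
\]
followed by a swap. Each arrow adds a function of one register bitwise to the other, and is therefore a sign unitary conjugated by Hadamard gates. Theorem~\ref{thm:layers} now gives the second claim. For the first, round each $\varphi$ to a multiple of $2^{-r}$. This changes each factor by at most $\pi2^{-r}$ in operator norm, so $r=\log(1/\varepsilon)+O(1)$ suffices.
\end{proof}

The corollary includes all diagonal unitaries, all classical reversible computations regardless of their circuit size, and coherently controlled swaps. A layer of arbitrary one-qubit gates is a product of three diagonal unitaries and two layers of Hadamard gates, so a constant number of such layers may be inserted as well.

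\section{Conclusions and future work}

We have shown that sign unitaries, and more generally all products of a constant number of Clifford and monomial unitaries, can be computed non-locally at quasi-polynomial cost. No position verification protocol in which the prover only applies such a unitary can therefore force its attackers to use exponential entanglement. The result is information-theoretic and asymptotic. The exponents are large, and the local operations are not computationally efficient.

Two questions remain open. The first is whether polynomial cost is possible for sign unitaries. The scheme of Section~\ref{sec:scheme} would inherit any improvement of Lemma~\ref{lem:pir}. The second is the cost of an arbitrary unitary. Every unitary can be approximated by a polynomial-size circuit with a Boolean oracle \cite{Synthesis}, but that circuit has too many layers for Theorem~\ref{thm:layers}. A synthesis with a constant number of Clifford and sign layers on quasi-polynomially many qubits would extend our bound to all unitaries. Conversely, an exponential lower bound for NLQC would have to rule out such a synthesis.

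\section*{Appendix: Proof of Lemma~\ref{lem:pir}}

We follow the plan of \cite{BPP}. The index is masked, the query is extended in $O(\log N)$ stages by padded multiples of the hidden random bits, and each stage lowers the degree of the remainder by a constant factor. The use of blocks of coordinates in characteristic two also appears there. In place of the flat polynomials and the correlation lemma of \cite{BPP}, we use the majority function and the reciprocal of an affine form.

Set
\[
J=\lceil\log_{8/7}N\rceil,\qquad t=2\lceil J\log N\rceil,\qquad \K=\F_{2^{t+1}} .
\]
Let $\gamma_0,\ldots,\gamma_t$ be a basis of $\K$ over $\F_2$. We use it to write elements of $\K$ as strings of $t+1$ bits. For $v\in\F_2^t$, let $\lambda(v)=\gamma_0+\sum_{i=1}^tv_i\gamma_i$, which is never zero.

\begin{lemma}\label{lem:reciprocal}
The function $1/\lambda$ has degree exactly $t$. For $1\leq e\leq N^J$, the function $\lambda^{e-1}$ has degree at most $t/2$.
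\end{lemma}
\begin{proof}
Let $\Pi(X)=\prod_w(X+w)$, where $w$ runs over the span of $\gamma_1,\ldots,\gamma_t$. The coefficient of $v^{[t]}$ in $1/\lambda$ is
\[
\sum_v1/\lambda(v)=\Pi'(\gamma_0)/\Pi(\gamma_0),
\]
where $\Pi'$ is the derivative. The roots of $\Pi$ form an $\F_2$-subspace, so $\Pi$ is a linear combination of the powers $X^{2^i}$ \cite[Ch.~3]{LN}. Thus $\Pi'$ is the constant $\prod_{w\neq0}w$, which is nonzero.

Each power $\lambda^{2^i}$ is affine on $\F_2^t$. Since $e-1<2^{t/2}$, the function $\lambda^{e-1}$ is a product of at most $t/2$ such powers.
\end{proof}

Let $M_s$ be the multilinear polynomial over $\F_2$ whose value at a point of $\F_2^s$ is one exactly when more than $s/2$ coordinates are one.

\begin{lemma}\label{lem:majority}
For $c\in\F_2$, every monomial of the polynomial $M_s(c+E_1,\ldots,c+E_s)+c$ contains at least $s/2$ of the variables $E_i$.
\end{lemma}
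\begin{proof}
Let $I\subseteq[s]$ with $|I|<s/2$, and set $E_i=0$ for $i\notin I$. More than half of the arguments now equal $c$, so the resulting multilinear polynomial vanishes on $\F_2^I$. It is therefore zero, and no monomial is supported within $I$.
\end{proof}

\emph{The queries.} We define a seed $\rho^{(j)}$ and a query $\tau^{(j)}$, both of $L_j$ bits, for $j=0,\ldots,J$. Let $\rho^{(0)}\in\F_2^N$ and $\tau^{(0)}=u=x+\rho^{(0)}$. To pass from $j$ to $j+1$, consider all sets $B\subseteq[N]$ of size $t$ and all $r\in[L_j]$. Append a \emph{pad} $p_{B,r}\in\K$ to the seed, and append the \emph{word}
\begin{equation}\label{eq:word}
w_{B,r}=p_{B,r}+\rho^{(j)}_r/\lambda(u_B)
\end{equation}
to the query. Finally, let $L=L_J$, $\rho=\rho^{(J)}$ and $Q_x(\rho)=\tau^{(J)}$.

Given $x$, the seed can be recovered from the query one stage at a time, so $Q_x$ is a bijection. For a fixed seed, each bit of the query depends on at most $t$ bits of $x$, which proves~(a). Moreover,
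\[
L\leq N\bigl(1+(t+1)N^t\bigr)^J=2^{O(\log^4N)} .
\]

\emph{A basis.} For each $T\subseteq[N]$, fix a partition of $T$ into $s=\lfloor|T|/t\rfloor$ blocks $B_1,\ldots,B_s$ of size $t$ and a rest $T_0$. Define
\[
\phi_T(u)=u^{T_0}\prod_{i=1}^s\lambda(u_{B_i})^{-1} .
\]
By Lemma~\ref{lem:reciprocal}, $\phi_T$ is a nonzero multiple of $u^T$ plus terms $u^S$ with $S\subsetneq T$. Hence, for every $\Delta$, the $\phi_T$ with $|T|\leq\Delta$ form a basis of the $\K$-valued functions of degree at most $\Delta$.

\emph{The answers.} Let $\Delta_j=\max\{t,(7/8)^jN\}$. We claim that for each $j\leq J$ there are a $\K$-valued function $A_j$ and polynomials $G_T$ over $\K$, of total degree at most $N^{j+1}$, such that
\begin{equation}\label{eq:invariant}
f(x)+A_j(\tau^{(j)})=\sum_{|T|\leq\Delta_j}\phi_T(u)\,G_T(\rho^{(j)})
\end{equation}
for all indices and seeds. For $j=0$, take $A_0=0$ and expand $f(u+\rho^{(0)})$ in the basis $\phi_T(u)$.

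Assume \eqref{eq:invariant} for some $j<J$, and consider a term with $|T|>t$. Write $\lambda_i=\lambda(u_{B_i})$ for the blocks of $T$. By \eqref{eq:word}, we have $\lambda_iw_{B_i,r}=\rho_r^{(j)}+\lambda_ip_{B_i,r}$. The values
\[
\hat\rho_{T,r}=M_s\bigl(\rho^{(j)}_r+\lambda_1p_{B_1,r},\ldots,\rho^{(j)}_r+\lambda_sp_{B_s,r}\bigr),
\]
for $r\in[L_j]$, are therefore functions of $\tau^{(j+1)}$ alone. So is
\[
A_{j+1}(\tau^{(j+1)})=A_j(\tau^{(j)})+\sum_{t<|T|\leq\Delta_j}\phi_T(u)\,G_T(\hat\rho_T).
\]
Passing from $A_j$ to $A_{j+1}$ leaves the terms of \eqref{eq:invariant} with $|T|\leq t$ unchanged. It replaces every other term by
\begin{equation}\label{eq:difference}
\phi_T(u)\bigl(G_T(\rho^{(j)})+G_T(\hat\rho_T)\bigr).
\end{equation}

Regard $\lambda_1,\ldots,\lambda_s$ as indeterminates and expand
\[
G_T(\hat\rho_T)=\sum_e\lambda_1^{e_1}\cdots\lambda_s^{e_s}\,H_e .
\]
As $M_s$ is multilinear, every $e_i$ is at most $N^{j+1}\leq N^J$. Each $H_e$ is a polynomial of total degree at most $sN^{j+1}\leq N^{j+2}$ in $\rho^{(j)}$ and the new pads. A pad is a $\K$-linear form in its bits, so the same bound holds for $H_e$ as a polynomial in $\rho^{(j+1)}$.

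For any fixed seed, each $\rho_r^{(j)}$ is a bit. By Lemma~\ref{lem:majority}, $\hat\rho_{T,r}$ then equals $\rho_r^{(j)}$ plus monomials that contain at least $s/2$ distinct $\lambda_i$. Thus, on every seed, $H_0=G_T(\rho^{(j)})$, and $H_e=0$ if $e\neq0$ has fewer than $s/2$ nonzero entries. It follows that \eqref{eq:difference} is a sum of terms
\[
\Bigl(u^{T_0}\prod_{i=1}^s\lambda(u_{B_i})^{e_i-1}\Bigr)H_e(\rho^{(j+1)})
\]
in which at least $s/2$ of the $e_i$ are positive. By Lemma~\ref{lem:reciprocal}, the function in parentheses has degree at most $|T|-st/4$. Since $st\geq|T|/2$, this is at most $7|T|/8\leq\Delta_{j+1}$. Expanding these functions in the basis above proves \eqref{eq:invariant} for $j+1$.

Finally, $\Delta_J=t$. Let $A_f$ be $A_J$ followed by an $\F_2$-linear map $\K\to\F_2$ that sends $1$ to $1$. Neither this map nor the shift $u=x+\rho^{(0)}$ increases degrees. So for each fixed $\rho$, the function $x\mapsto f(x)+A_f(Q_x(\rho))$ has degree at most $t$. Taking $B_f(\rho)$ to be its vector of coefficients proves~(b). \hfill$\square$

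\begin{thebibliography}{99}

\bibitem{KMS} A.~Kent, W.~J. Munro, and T.~P. Spiller, ``Quantum tagging: Authenticating location via quantum information and relativistic signaling constraints,'' \emph{Phys. Rev. A}, vol.~84, 012326, 2011.

\bibitem{BCF} H.~Buhrman, N.~Chandran, S.~Fehr, R.~Gelles, V.~Goyal, R.~Ostrovsky, and C.~Schaffner, ``Position-based quantum cryptography: Impossibility and constructions,'' \emph{SIAM J. Comput.}, vol.~43, no.~1, 2014.

\bibitem{Vaidman} L.~Vaidman, ``Instantaneous measurement of nonlocal variables,'' \emph{Phys. Rev. Lett.}, vol.~90, 010402, 2003.

\bibitem{BK} S.~Beigi and R.~K\"onig, ``Simplified instantaneous non-local quantum computation with applications to position-based cryptography,'' \emph{New J. Phys.}, vol.~13, 093036, 2011.

\bibitem{MayNotes} A.~May, ``Entanglement cost in non-local quantum computation,'' arXiv:2605.02840, 2026.

\bibitem{Speelman} F.~Speelman, ``Instantaneous non-local computation of low T-depth quantum circuits,'' in \emph{Proc. TQC}, 2016.

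\bibitem{ABMSV} R.~Allerstorfer, H.~Buhrman, A.~May, F.~Speelman, and P.~Verduyn Lunel, ``Relating non-local quantum computation to information theoretic cryptography,'' \emph{Quantum}, vol.~8, 1387, 2024.

\bibitem{Bogner} K.~Bogner, ``Linear entanglement suffices for $f$-routing,'' arXiv:2611.30947, 2026.

\bibitem{MayCDS} A.~May, ``Conditional disclosure of secrets with polynomial randomness and quantum communication,'' arXiv:2612.12420, 2026.

\bibitem{Bluhm} A.~Bluhm, S.~H\"ofer, A.~May, M.~Stasiuk, P.~Verduyn Lunel, and H.~Yuen, ``A complexity theory for non-local quantum computation,'' \emph{Quantum}, vol.~10, 2152, 2026.

\bibitem{JKPP} M.~Junge, A.~M. Kubicki, C.~Palazuelos, and D.~P\'erez-Garc\'ia, ``Geometry of Banach spaces: A new route towards position based cryptography,'' \emph{Commun. Math. Phys.}, vol.~394, 2022.

\bibitem{MPP} I.~M. Moreno-Cuadrado, C.~Palazuelos, and D.~P\'erez-Garc\'ia, ``Exponential lower bounds for low-degree strategies in position-based quantum cryptography,'' arXiv:2609.35592, 2026.

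\bibitem{AHPH} M.~Allaix, L.~Holzbaur, T.~Pllaha, and C.~Hollanti, ``Quantum private information retrieval from coded and colluding servers,'' arXiv:2001.05883, 2020.

\bibitem{SH} S.~Song and M.~Hayashi, ``Capacity of quantum private information retrieval with collusion of all but one of servers,'' in \emph{Proc. IEEE Information Theory Workshop}, 2019.

\bibitem{BPP} M.~Ball, V.~Podolskii, and M.~Prior, ``Quasipolynomial-size private simultaneous messages, improved PIR and LDC,'' arXiv:2612.15483, 2026.

\bibitem{NC} M.~A. Nielsen and I.~L. Chuang, \emph{Quantum Computation and Quantum Information}. Cambridge University Press, 2000.

\bibitem{GC} D.~Gottesman and I.~L. Chuang, ``Demonstrating the viability of universal quantum computation using teleportation and single-qubit operations,'' \emph{Nature}, vol.~402, 1999.

\bibitem{KdW} I.~Kerenidis and R.~de Wolf, ``Exponential lower bound for 2-query locally decodable codes via a quantum argument,'' \emph{J. Comput. Syst. Sci.}, vol.~69, no.~3, 2004.

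\bibitem{CGKS} B.~Chor, O.~Goldreich, E.~Kushilevitz, and M.~Sudan, ``Private information retrieval,'' \emph{J. ACM}, vol.~45, no.~6, 1998.

\bibitem{CEMM} R.~Cleve, A.~Ekert, C.~Macchiavello, and M.~Mosca, ``Quantum algorithms revisited,'' \emph{Proc. R. Soc. Lond. A}, vol.~454, 1998.

\bibitem{Synthesis} OpenAI, ``Polynomial-time unitary synthesis from a Boolean oracle,'' preprint, github.com/openai/math, 2026.

\bibitem{LN} R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd~ed. Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
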